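\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{label=(\alph*),font=\normalfont}
\usepackage[margin=30truemm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{quest}[thm]{Question}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Real}{Re}

\title[Simple closed geodesics and zeta zeros]{On the error term in the count of simple closed geodesics on a punctured torus}
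\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11P21; Secondary: 11M26, 11J06, 32G15}

\begin{document}

\begin{abstract}
We determine the mean square exponent of the error term in the count of simple closed geodesics on almost every hyperbolic punctured torus: it is the supremum of the real parts of the zeros of $\zeta(s)$. For these surfaces, the mean square form of a bound conjectured by McShane and Rivin is thus equivalent to the Riemann hypothesis. We also show that, off a proper analytic subset of Teichm\"uller space, the error is $\Omega(L^{1/2}(\log\log L)^{1/4-\eps})$. On the Riemann hypothesis there are no exceptions, and the result applies to the Markoff numbers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\TT$ be the Teichm\"uller space of complete finite-area hyperbolic metrics on the once-punctured torus, and let $X\in\TT$. Each primitive class $v\in H_1(X,\ZZ)\cong\ZZ^2$ contains a unique simple closed geodesic, and McShane and Rivin~\cite{MR1,MR2} showed that its length $\ell(v)$ extends to a norm on $\RR^2$. If the unit ball of this norm has area $2a_X$, we write the number of unoriented simple closed geodesics of length at most $L$ as
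\[
N_X(L)=\frac{a_X}{\zeta(2)}L^2+E_X(L).
\]
Our subject is the true size of $E_X(L)$.

\subsection{The conjecture of McShane and Rivin}
On the modular torus, the simple closed geodesics correspond to the positive integer solutions of the Markoff equation $m_1^2+m_2^2+m_3^2=3m_1m_2m_3$. In 1982, Zagier~\cite{Zagier} proved that the number $\mathcal M(x)$ of solutions with $m_1\le m_2\le m_3\le x$ is
\[
C_0(\log 3x)^2+O\big(\log x\,(\log\log x)^2\big),\qquad C_0=0.1807\dots.
\]
In 1995, McShane and Rivin obtained $E_X(L)\ll L\log L$ for every $X$. Mirzakhani~\cite{Mirzakhani} found the asymptotic formula on all hyperbolic surfaces of finite area, and Eskin, Mirzakhani and Mohammadi~\cite{EMM} saved a small power of the main term on closed surfaces. For recent work on the torus, see Risager~\cite{Risager}.

McShane and Rivin left open whether the error is better than linear at any point of moduli space, and they proposed the following.

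\begin{conj*}[McShane--Rivin~\cite{MR2}]
If $X$ is the modular torus, then $E_X(L)\ll_\eps L^{1/2+\eps}$ for all $\eps>0$.
\end{conj*}

We find the correct exponent, in mean square, for almost every $X$. Put
\[
\Theta=\sup\{\Real\rho:\zeta(\rho)=0\},\qquad
\Theta_X=\limsup_{Y\to\infty}\frac{1}{2\log Y}\log\Big(\frac1Y\int_Y^{2Y}E_X(L)^2\,dL\Big).
\]

\begin{thm}\label{thm:order}
For Lebesgue almost every $X\in\TT$ and every $\eps>0$, the following hold.
\begin{enumerate}
\item $\Theta_X=\Theta$.
\item $E_X(L)\ll L^{1/(2-\Theta)+\eps}$, and $E_X(L)\ll L\exp(-c\sqrt{\log L})$ for some $c>0$.
\item $E_X(L)=\Omega_\pm(L^{\Theta-\eps})$.
\end{enumerate}
\end{thm}

\begin{cor}
The Riemann hypothesis is equivalent to the assertion that $\Theta_X\le\frac12$ for almost all $X$, and also to the same assertion for a set of $X$ of positive measure.
\end{cor}

\begin{rmk}
The exponent in (b) is $\frac23+\eps$ on the Riemann hypothesis. The recently announced zero-free half-plane $\Real s>\frac78$ (see~\cite{BK}), which we do not use, gives $\frac89+\eps$. We know of no earlier power saving over $L$ for any $X$. The conjecture as originally stated remains open: we reach the exponent $\frac12$ only in mean square, and we cannot show that the modular torus is one of the surfaces in Theorem~\ref{thm:order}.
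\end{rmk}

Theorem~\ref{thm:order} is proved in Section~\ref{sec:order}. We reduce it to lattice point problems in triangles, of the kind studied by Hardy and Littlewood~\cite{HL2}. For (b), we split the M\"obius sum as Montgomery and Vaughan~\cite{MV81} did for squarefree numbers, and as Huxley and Nowak~\cite{HN} did for primitive points in smooth convex domains.

\subsection{Oscillations beyond the square root}
It is natural to ask next whether $E_X(L)\ll L^{1/2}$. The corresponding question for the Mertens function is open, and the negative answer of Ingham~\cite{Ingham} requires the linear independence of the ordinates of the zeros. In the present problem no such hypothesis is needed.

\begin{thm}\label{thm:omega}
Consider the statements
\begin{equation}\label{eq:omega}
E_X(L)=\Omega_\pm(L^{1/2}),\qquad E_X(L)=\Omega\big(L^{1/2}(\log\log L)^{\kappa}\big)\quad\text{for every }\kappa<\tfrac14.
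\end{equation}
\begin{enumerate}
\item Unconditionally, \eqref{eq:omega} holds for all $X$ outside a proper real-analytic subset of $\TT$.
\item On the Riemann hypothesis, \eqref{eq:omega} holds for every $X\in\TT$.
\end{enumerate}
\end{thm}

On the modular torus, $N_X(L)=6\mathcal M(x)+O(1)$ when $3x=2\cosh(L/2)$. Hence part (b) has the following consequence.

\begin{cor}
On the Riemann hypothesis, $\mathcal M(x)-C_0(\log 3x)^2$ is $\Omega_\pm(\sqrt{\log x})$, and it is $\Omega(\sqrt{\log x}\,(\log\log\log x)^{\kappa})$ for every $\kappa<\frac14$.
\end{cor}

We prove Theorem~\ref{thm:omega} in Section~\ref{sec:omega}. The sum over zeros attached to $E_X(L)$ is almost periodic in $\log L$, so a value that it takes at small $L$, where the functional equation evaluates it, recurs at large $L$. This principle is due to Jurkat~\cite{Jurkat}; see also Anderson and Stark~\cite{AS} and Kaczorowski and Wiertelak~\cite{KW}. Here the large values come from long, nearly arithmetic progressions of simple lengths.

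\section{Preliminaries}

\subsection{Notation and conventions}
We keep the following notation.
\begin{itemize}
\item $s=\sigma+it$, and $\rho$ is a nontrivial zero of $\zeta(s)$.
\item $|v|$ is the $\ell^1$ norm on $\RR^2$, and $\|x\|$ is the distance from $x\in\RR$ to $\ZZ$.
\item $c$ and $C$ are positive constants that may change from line to line. All constants may depend on $X$ and $\eps$, and we often omit the subscript $X$.
\item Sums over $\pm v$ run over the nonzero $v\in\ZZ^2$ modulo sign.
\item $\Delta(R)=\#\{\pm v:\ell(v)\le R\}-aR^2$ for $R>0$.
\end{itemize}
By M\"obius inversion,
\begin{equation}\label{eq:mobius}
E(L)=\sum_{d\ge1}\mu(d)\Delta(L/d).
\end{equation}
We also recall that for fixed $\sigma>\Theta$, $\sigma\neq1$, and all $D\ge\frac12$,
\begin{equation}\label{eq:littlewood}
m_D(s):=\frac1{\zeta(s)}-\sum_{d\le D}\frac{\mu(d)}{d^s}\ll D^{\Theta-\sigma+\eps}(1+|t|)^\eps;
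\end{equation}
the proof in \cite[\S\S14.2, 14.25]{Titchmarsh} for $\Theta=\frac12$ applies to any $\Theta$.

\subsection{Lengths in Farey cones}
A \emph{Farey cone} is a pair $\fc=(v,w)$ obtained from $((1,0),(0,1))$ or $((0,1),(-1,0))$ by repeatedly subdividing $(v,w)$ into $(v,v+w)$ and $(v+w,w)$. Its \emph{points} are the vectors $mv+nw$ with integers $m\ge1$, $n\ge0$. We put
\[
|\fc|=|v+w|,\quad \alpha=\ell(v),\quad\beta=\ell(w),\quad\theta_\fc=\alpha/\beta,\quad\delta_\fc=\alpha+\beta-\ell(v+w),
\]
and we let $\varphi_\fc$ be the linear form that agrees with $\ell$ at $v$ and $w$. There are $O(n)$ cones with $|\fc|=n$.

Finitely many subdivisions of the two initial cones produce a \emph{Farey partition}. The points of its cones represent each class $\pm v$ once, and by telescoping
\begin{equation}\label{eq:telescope}
\sum_{\fc}\Big(\frac1\alpha-\frac1\beta\Big)=0,
\end{equation}
the sum being over the partition. Subdividing until $|\fc|>H$ for every cone gives a partition $\PP_H$ with $O(H^2)$ cones, each with $|\fc|\le2H$.

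Let $(\alpha,\tau)$ be Fenchel--Nielsen coordinates along $v$, with the origin of $\tau$ chosen to minimize $\ell(w)$. We use the classical formula
\begin{equation}\label{eq:FN}
\cosh\frac{\ell(w+jv)}2=\coth\frac\alpha2\,\cosh\frac{\tau+j\alpha}2\qquad(j\in\ZZ),
\end{equation}
and Wolpert's theorem~\cite{Wolpert} that the measure $d\alpha\,d\tau$ on $\TT$ does not depend on $v$. With $S=\sinh\frac\alpha2\sinh\frac\beta2$, formula \eqref{eq:FN} gives $|\partial\beta/\partial\tau|=(1-S^{-2})^{1/2}$. It also gives
\begin{equation}\label{eq:defect}
\cosh\frac{\ell(v+w)}2=\cosh\frac{\alpha+\beta}2-S\big(1-(1-S^{-2})^{1/2}\big)\quad\text{if }\ell(v+w)\ge\ell(v-w).
\end{equation}
When $\Real\alpha,\Real\beta\ge c$ and $\Real(\alpha+\beta)$ is large, we have $|S|\asymp e^{\Real(\alpha+\beta)/2}$. In this range \eqref{eq:defect} defines $\delta_\fc$ as a holomorphic function of $(\alpha,\beta)$, and
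\begin{equation}\label{eq:small-defect}
\delta_\fc\ll e^{-\Real(\alpha+\beta)}.
\end{equation}
The next lemma is the exponential flatness of McShane and Rivin, in a form that allows complex parameters.

\begin{lem}\label{lem:flat}
Every $X\in\TT$ has a complex neighborhood to which all the functions $\ell(v)$, $v$ primitive, extend holomorphically, with $|\ell(v)|\asymp|v|$, $|\arg\ell(v)|\le\pi/8$, and $\delta_\fc\ll e^{-c|\fc|}$. At $X$ itself, every point $u$ of a cone $\fc$ satisfies
\[
0\le\varphi_\fc(u)-\ell(u)\ll e^{-c|\fc|}|u|.
\]
Consequently $\sum_{\fc\in\PP_H}(2\alpha\beta)^{-1}=a+O(e^{-cH})$.
\end{lem}
\begin{proof}
Suppose that $|v|\le|w|$, the other case being symmetric. As $\det(v,w)=1$, we have $v=rw+O(1/|w|)$ with $r=|v|/|w|$. Thus $\ell(v+w)-\ell(v-w)\ge2r\ell(w)-O(1/|w|)$, and \eqref{eq:defect} holds near $X$ once $|\fc|$ is large.

Passing from $\fc$ to one of its halves changes $\varphi_\fc$ by $O(|\fc||\delta_\fc|)$ and strictly increases $|\fc|$. By \eqref{eq:small-defect}, the total change along any chain of subdivisions starting at $\fc$ is $\ll\sum_{n\ge|\fc|}ne^{-cn}$. Some such chain ends with a cone having $u$ on an edge. This proves the assertions at $X$, the lower bound being the triangle inequality.

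Now fix a small $\eta>0$ and then a large $H$. Choose the complex neighborhood so that the finitely many forms arising in the construction of $\PP_H$ are holomorphic and within $\eta$ of their values at $X$. Extend the remaining lengths recursively by \eqref{eq:defect}. As long as the forms stay within $2\eta$ of their values at $X$, we have $\Real\ell(v)\gg|v|$, so \eqref{eq:small-defect} applies. For large $H$, the same summation then shows inductively that they do stay within $2\eta$.
\end{proof}

\subsection{The zeta function of the norm}
For $\sigma>2$, set $Z_X(s)=\sum_{\pm v}\ell(v)^{-s}$. The corresponding sum over simple closed geodesics is $Z_X(s)/\zeta(s)$.

\begin{prop}\label{prop:zeta}
The function $Z_X$ has the following properties.
\begin{enumerate}
\item It extends holomorphically to $\sigma>0$, apart from a simple pole at $s=2$ with residue $2a$. It is $O(|t|^3)$ for $|t|\ge1$ in each strip $0<\sigma_0\le\sigma\le\sigma_1$.
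\item For each $\rho$, the function $X\mapsto Z_X(\rho)$ is real-analytic on $\TT$ and not identically zero.
\end{enumerate}
\end{prop}

The proof is given in Section~\ref{sec:details}. Define
\[
f(y)=e^{-y/2}\Big(N(e^y)-\frac{ae^{2y}}{\zeta(2)}\mathbf 1_{y>0}\Big),\qquad
F(s)=\frac{Z(s)}{s\zeta(s)}-\frac{a}{\zeta(2)(s-2)}.
\]
Then $f(y)=e^{-y/2}E(e^y)$ for $y>0$, $f$ vanishes near $-\infty$, and for $\sigma>2$,
\begin{equation}\label{eq:laplace}
F(s)=\int_{\RR}f(y)e^{-(s-1/2)y}\,dy.
\end{equation}

\begin{lem}\label{lem:landau}
If $F$ has a pole at $\rho$, then $\Theta_X\ge\Real\rho$ and $E_X(L)=\Omega_\pm(L^{\Real\rho})$.
\end{lem}
\begin{proof}
By Cauchy--Schwarz, \eqref{eq:laplace} converges absolutely for $\sigma>\Theta_X$, which gives the first claim. Since $F$ has no singularity on the positive real axis, the second is Landau's oscillation theorem \cite[\S15.1]{MV}.
\end{proof}

\section{Proof of Theorem \ref{thm:order}}\label{sec:order}

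By Proposition~\ref{prop:zeta}(b), almost every $X$ has $Z_X(\rho)\ne0$ for all $\rho$. Lemma~\ref{lem:landau} then gives (c) and the inequality $\Theta_X\ge\Theta$. For the upper bounds, call $X$ \emph{Diophantine} if
\begin{equation}\label{eq:dioph}
\|q\theta_\fc\|\ge|\fc|^{-5}q^{-1}(\log 2q)^{-2}
\end{equation}
for all integers $q\ge1$ and all but finitely many cones $\fc$.

\begin{lem}
Almost every $X$ is Diophantine.
\end{lem}
\begin{proof}
Restrict $X$ to a compact set and let $|\fc|$ be large. The map $X\mapsto(\alpha,\beta)$ is at most two-to-one by \eqref{eq:FN}. Its Jacobian with respect to $d\alpha\,d\tau$ is at least $\frac12$, and its image lies in $(0,C|\fc|]^2$. Hence the set where $\|q\theta_\fc\|<\eta$ has measure $O(|\fc|^2\eta)$. With $\eta$ the right side of \eqref{eq:dioph}, this is summable over $\fc$ and $q$, and the Borel--Cantelli lemma applies.
\end{proof}

\begin{lem}\label{lem:mean}
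Let $X$ be Diophantine. Then $\Delta(R)\ll(\log R)^{11}$ for $R\ge2$, and for fixed $0<\sigma<1$,
\[
\int_T^{2T}\Big|\frac{Z(\sigma+it)}{\sigma+it}\Big|^2dt\ll T^{-\sigma+\eps}\qquad(T\ge1).
\]
\end{lem}
\begin{proof}
Take $H=C\log R$, and let $\psi(x)=\{x\}-\frac12$. The number of points $u$ of $\fc\in\PP_H$ with $\varphi_\fc(u)\le R$ is
\[
\frac{R^2}{2\alpha\beta}+\frac R2\Big(\frac1\alpha-\frac1\beta\Big)-\sum_{m\le R/\alpha}\psi\Big(\frac R\beta-m\theta_\fc\Big)+O(H).
\]
By the inequalities of Koksma and Erd\H os--Tur\'an, the sum is $\ll1+\sum_{q\le R}(q\|q\theta_\fc\|)^{-1}$. By \eqref{eq:dioph}, the points $q\theta_\fc$ with $0\le q\le Q$ are spaced $\gg H^{-5}Q^{-1}(\log2Q)^{-2}$ apart modulo $1$. Summing dyadically, we obtain the bound $O(H^5\log^4R)$. Now sum over $\fc$ and use \eqref{eq:telescope}. By Lemma~\ref{lem:flat}, the count for $\ell$ lies between these counts at $R$ and at $R+1/R$, and the main terms agree up to $O(1)$. This proves the first claim.

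It follows that $Z(s)/s=\int_0^\infty\Delta(R)R^{-s-1}dR$ for $0<\sigma<2$. Let $h=1/T$. For $Q\ge1$, the variation of $\Delta$ on $[Q,6Q]$ is $O(Q^2)$, so
\[
\int_Q^{2Q}|\Delta(Re^h)-\Delta(R)|^2\,\frac{dR}R\ll Q^\eps\min(1,hQ^2).
\]
Therefore $\int_0^\infty|\Delta(Re^h)-\Delta(R)|^2R^{-2\sigma-1}dR\ll h^{\sigma-\eps}$, the range $R\le1$ contributing $O(h)$. The difference has Mellin transform $(e^{hs}-1)Z(s)/s$, and $|e^{hs}-1|\gg1$ for $T\le t\le2T$. Plancherel's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Let $X$ be Diophantine. Let $E_D(L)$ be the part of \eqref{eq:mobius} with $d>D$. If $D=L/R$ with $R\ge2$, then Lemma~\ref{lem:mean} gives
\begin{equation}\label{eq:split}
E(L)=E_D(L)+O\big(LR^{-1}\log^{11}L\big).
\end{equation}
The function $d\mapsto\Delta(L/d)$ has variation $O(R^2)$ on $d>D$, and it equals $-aL^2/d^2$ for $d>CL$. Partial summation and the prime number theorem give $E_D(L)\ll R^2L\exp(-c\sqrt{\log L})$. Taking $R=\exp(\frac c3\sqrt{\log L})$ proves the second bound in (b). In particular, the theorem holds if $\Theta=1$.

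Suppose that $\Theta<\sigma<1$. Let $g\ge0$ be smooth, supported in $[-1,1]$, and of integral $1$, and put $\tilde g(w)=\int g(u)e^{wu}du$. Mellin inversion on the line $\frac32$, followed by a shift of contour, gives
\begin{equation}\label{eq:smoothed}
\int E_D(Le^{hu})g(u)\,du=\frac1{2\pi i}\int_{(\sigma)}\frac{Z(s)}s\,m_D(s)\,\tilde g(hs)L^s\,ds\qquad(0<h\le1).
\end{equation}
Here $\tilde g(hs)\ll(1+h|t|)^{-2}$.

First take $D=\frac12$, so that $E_D=E$. By \eqref{eq:littlewood} and Lemma~\ref{lem:mean}, the function $Z(s)m_D(s)/s$ is square-integrable on the line $\sigma$. Plancherel's theorem and Fatou's lemma, as $h\to0$, show that $\int_0^\infty E(L)^2L^{-2\sigma-1}dL<\infty$. Hence $\Theta_X\le\sigma$, and (a) follows.

Next take $D=L/R$ and $h=R^{-2}$. By Cauchy--Schwarz on dyadic ranges, the right side of \eqref{eq:smoothed} is $O(L^\sigma R^{1-\sigma+\eps})$. The left side differs from $E_D(L)$ by $O(hL^2/D)$, plus at most the number of pairs $(d,\pm v)$ with $d>D$ and $Le^{-h}\le d\,\ell(v)\le Le^h$. That number is
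\[
\ll\sum_{\ell(v)\le 3R}\Big(1+\frac{hL}{\ell(v)}\Big)\ll R^2+\frac LR.
\]
With \eqref{eq:split} and $\sigma$ close to $\Theta$, we obtain $E(L)\ll L^\eps(L/R+R^2+L^\Theta R^{1-\Theta})$. The choice $R=L^{(1-\Theta)/(2-\Theta)}$ proves the first bound in (b).
\end{proof}

\section{Failure of the square-root bound}\label{sec:omega}

Suppose that some zero $\rho$ has $\Real\rho>\frac12$. Then Lemma~\ref{lem:landau} gives \eqref{eq:omega} outside the set $\{X:Z_X(\rho)=0\}$, which is a proper analytic subset by Proposition~\ref{prop:zeta}(b). It therefore suffices to prove Theorem~\ref{thm:omega}(b). Throughout this section we assume the Riemann hypothesis, and $X$ is arbitrary.

\subsection{The sum over zeros}
Call $V$ \emph{admissible} if no ordinate of a zero lies within $c_1/\log V$ of $V$, and $|\zeta(\sigma+iV)|\ge V^{-C_1}$ for $\frac14\le\sigma\le4$. For suitable absolute constants $c_1$ and $C_1$, the averaging argument of \cite[\S9.7]{Titchmarsh} finds an admissible $V$ in every sufficiently distant unit interval. For such $V$, put
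\[
P_V(y)=\frac1{2\pi i}\oint F(s)e^{(s-1/2)y}\,ds,
\]
the integral being taken around the rectangle $\frac14\le\sigma\le\frac34$, $|t|\le V$. Trivially,
\begin{equation}\label{eq:P-trivial}
P_V(y)\ll V^Ce^{|y|/4}.
\end{equation}
We need a quantitative form of Jurkat's principle which assumes nothing about the spacing of the zeros. It is proved in Section~\ref{sec:details}.

\begin{lem}\label{lem:recur}
Suppose that $E(L)\ll L^{1/2}(\log\log L)^\kappa$, where $0<\kappa<\frac14$. Then the poles of $F$ on the critical line are simple, and for admissible $V$,
\begin{equation}\label{eq:P-bound}
P_V(y)\ll V^\kappa\log^2V\qquad(|y|\le V).
\end{equation}
\end{lem}

The conclusion of this lemma also holds if $F$ has no pole on the critical line, since then $P_V=0$. In view of Lemma~\ref{lem:landau}, both parts of \eqref{eq:omega} will follow once that conclusion is shown to be false. We assume it from now on, and let $T$ be large and $\eps$ small.

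\subsection{Application of the functional equation}
For $\Real z>0$, define
\[
\Psi(z)=\sum_{\pm v}e^{-z\ell(v)},\qquad
\Psi_0(z)=\Psi(z)-\frac{2a}{z^2}=\frac1{2\pi i}\int_{(1/4)}Z(s)\Gamma(s)z^{-s}\,ds.
\]
As in the identity of Ramanujan, Hardy and Littlewood~\cite{HL1}, the functional equation gives two expressions for one integral:
\begin{equation}\label{eq:W}
W(z):=\frac1{2\pi i}\int_{(1/4)}\frac{Z(s)\Gamma(s)}{\zeta(1-s)}z^{-s}\,ds
=\frac1{2\pi i}\int_{(1/4)}\frac{Z(s)}{\zeta(s)}\,\frac{(z/2\pi)^{-s}}{2\cos(\pi s/2)}\,ds.
\end{equation}

\begin{lem}\label{lem:W}
If $z=\lambda(1/U-2\pi i)$ with $1\le U\le T$ and $T^{-1}\le\lambda\le T$, then
\[
W(z)\ll U\big(\lambda^{-1/2}T^{\kappa+\eps}+\lambda^{-4}\big).
\]
\end{lem}
\begin{proof}
Take an admissible $V=T\log^2T+O(1)$. Away from its poles, the last factor in \eqref{eq:W} is $O(\lambda^{-\sigma}e^{-c|t|/U})$. Move the part $|t|\le V$ of the second integral to the line $\sigma=4$. The tails and the horizontal segments are smaller than any power of $T$. The new line contributes $O(U\lambda^{-4})$, and the real poles, at $s=2$ and $s=3$, contribute $O(\lambda^{-2}+\lambda^{-3})$.

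To treat the zeros, let $\omega=z/2\pi$ and $b(L)=\omega L/(\pi(1+\omega^2L^2))$. For $|\sigma|<1$,
\[
\frac{s\,\omega^{-s}}{2\cos(\pi s/2)}=-\int_0^\infty b'(L)L^s\,dL.
\]
The residues at the zeros therefore sum to $-\int_0^\infty P_V(\log L)L^{1/2}b'(L)\,dL$. The range $|\log L|>V$ is negligible by \eqref{eq:P-trivial}. In the remaining range we use \eqref{eq:P-bound} and the estimate $\int_0^\infty L^{1/2}|b'(L)|\,dL\ll U\lambda^{-1/2}$.
\end{proof}

Let $z$ be as in the lemma, and let $1\le M\le\lambda T$. In $W(z/m)$, for $m\le M$, we replace $1/\zeta(1-s)$ by its Dirichlet series truncated at $T^B/m$. By \eqref{eq:littlewood} and Proposition~\ref{prop:zeta}(a), the error is $O(1)$ if $B$ is a large absolute constant. Hence
\begin{equation}\label{eq:inversion}
\sum_{m\le M}\frac{W(z/m)}m=\Psi_0(z)+\sum_{M<n\le T^B}\frac{b_n}n\,\Psi_0(z/n)+O(\log T),
\end{equation}
where $b_n=\sum_{m\mid n,\,m\le M}\mu(n/m)\ll T^\eps$.

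\subsection{Large values of $\Psi_0$}
Take $H=C\log T$ with $C$ large. For $\Real z\ge T^{-B-1}$ and $|z|\ll T$, Lemma~\ref{lem:flat} gives
\begin{equation}\label{eq:polygon}
\Psi(z)=\sum_{\fc\in\PP_H}\Psi_\fc(z)+O(1),\qquad\Psi_\fc(z)=\frac1{(e^{\alpha z}-1)(1-e^{-\beta z})}.
\end{equation}
If in addition $|z|\ll H^{-2}$, we may expand each term at $z=0$. By \eqref{eq:telescope} and the last assertion of Lemma~\ref{lem:flat}, we find that
\begin{equation}\label{eq:central}
\Psi_0(z)\ll H^3.
\end{equation}
The size of the large values is measured by
\[
A=\max_{\fc\in\PP_H}\ \max_{q\ge1}\ q^{-1/2}\min\Big(\frac Tq,\frac1{\|q\theta_\fc\|}\Big).
\]
Dirichlet's approximation theorem gives $A\ge T^{1/4}$, so the maximum is attained with $q\le T^{1/2}$.

\begin{lem}\label{lem:large}
There are $\lambda$ and $R$ with $H^{-2}\le\lambda\le T^{1/2+\eps}$, $T^{1/5}\le R\le T$ and $U:=\lambda R\le T$, such that $z=1/R-2\pi i\lambda$ satisfies
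\[
|\Psi_0(z)|\gg U\lambda^{-1/2}AT^{-3\eps}.
\]
\end{lem}
\begin{proof}
Let $\fc$ and $q$ attain the maximum, and let $p$ be the integer nearest to $q\theta_\fc$. Put $R=Aq^{1/2}T^{-\eps}$ and $\Lambda=qT^{\eps/2}$. Then $R\Lambda\le T$ and $|q\theta_\fc-p|\le T^{-\eps}/R$. For $1\le m,n\le R/H$, we have
\[
\ell(mv+nw)=\frac\beta q(mp+nq)+O\Big(\frac{T^{-\eps}}q\Big)\ll R,
\]
and the integer $mp+nq$ takes $O(qR)$ values. Fix an integer $k\ge1/\eps$. By Cauchy--Schwarz, there are $\gg(R/H)^{4k}/(qR)$ pairs of $k$-tuples of these points whose total lengths differ by $O(T^{-\eps}/q)=o(1/\Lambda)$. Since the coefficients of $\Psi$ and the Fej\'er kernel are nonnegative,
\[
\int_{-\Lambda}^{\Lambda}\Big(1-\frac{|\lambda|}\Lambda\Big)\Big|\Psi\Big(\frac1R-2\pi i\lambda\Big)\Big|^{2k}d\lambda\gg T^{\eps/2}H^{-4k}R^{4k-1}.
\]
By \eqref{eq:central}, the range $|\lambda|\le H^{-2}$ contributes only $O(R^{4k-1})$. As the integrand is even, some $\lambda\in[H^{-2},\Lambda]$ has $|\Psi(z)|^{2k}\ge R^{4k-1}/\Lambda\ge R^{4k}/T$. Thus $|\Psi_0(z)|\gg R^2T^{-\eps}$. Finally, $R^2=U\lambda^{-1/2}\cdot R\lambda^{-1/2}$ and $R\lambda^{-1/2}\ge AT^{-2\eps}$.
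\end{proof}

The next lemma shows that the other terms of \eqref{eq:inversion} cannot cancel this value.

\begin{lem}\label{lem:sparse}
Let $z$ be as in Lemma~\ref{lem:large}, let $\fc\in\PP_H$, and let $1\le Q\le\lambda H^2$. Then
\[
\sum_{Q<n\le2Q}|\Psi_\fc(z/n)|\ll U\lambda^{-1/2}AQ^{1/2}T^{4\eps}.
\]
\end{lem}
\begin{proof}
Put $R'=RQ$, $\lambda_n=\lambda/n$, and $G(x)=\min(R',\|x\|^{-1})$. Then
\[
\Psi_\fc(z/n)\ll G(\lambda_n\alpha)G(\lambda_n\beta).
\]
Since $Q\le U$, the numbers $\lambda_n$ are spaced $\gg1/R'$ apart. Group them according to the integer $k$ nearest to $\lambda_n\beta$, so that $0\le k\le K$ with $K=C\lambda H/Q$. Each group lies in an interval of length $O(1)$. The sum of $G(\lambda_n\alpha)+G(\lambda_n\beta)$ over one group is therefore $O(HR'\log T)$.

If $k=0$, then $G(\lambda_n\beta)\ll H^2$. If $k\ge1$, then $\|k\theta_\fc\|\le\|\lambda_n\alpha\|+\theta_\fc\|\lambda_n\beta\|$, so one of the two factors is $O(HG(k\theta_\fc))$. The sum in the lemma is thus
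\begin{equation}\label{eq:sparse}
\ll T^\eps R'\Big(1+\sum_{1\le k\le K}G(k\theta_\fc)\Big).
\end{equation}
Suppose that $K\ge1$, and let $r$ be the least integer in $[1,K]$ minimizing $\|r\theta_\fc\|$. The points $k\theta_\fc$, $0\le k\le K$, are $\|r\theta_\fc\|$-separated modulo $1$, so the inner sum is $O(\|r\theta_\fc\|^{-1}\log T)$. Also, $\theta_\fc$ lies within $r^{-2}$ of a reduced fraction with denominator $r$. Summing in blocks of length $r$ gives the second bound $O((K/r)(R'+r\log T))$. Since $KR'\ll HT$ and $K\ll HT^{1/2+\eps}$, the inner sum is
\[
\ll T^\eps\Big(\min\Big(\frac Tr,\frac1{\|r\theta_\fc\|}\Big)+K\Big)\ll T^{2\eps}AK^{1/2}.
\]
We insert this in \eqref{eq:sparse}, noting that $AK^{1/2}\gg1$ and $R'K^{1/2}\ll H^{1/2}U\lambda^{-1/2}Q^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:omega}]
Apply \eqref{eq:inversion} with the $z$ of Lemma~\ref{lem:large} and $M=T^{20\eps}$. For $n>\lambda H^2$ we use \eqref{eq:central}. For smaller $n$ we use \eqref{eq:polygon}, the bound $(n/z)^2\ll H^4$, and Lemma~\ref{lem:sparse}. The sum over $n$ is then
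\[
\ll U\lambda^{-1/2}AM^{-1/2}T^{6\eps}+T^{2\eps}\ll U\lambda^{-1/2}AT^{-4\eps},
\]
which is $o(|\Psi_0(z)|)$. By Lemma~\ref{lem:W}, the left side of \eqref{eq:inversion} is
\[
\ll U\lambda^{-1/2}\big(M^{1/2}T^{\kappa+\eps}+M^4H^7\big).
\]
Hence $T^{1/4}\le A\ll T^{\kappa+100\eps}$. This is false for small $\eps$ and large $T$.
\end{proof}

\section{Proofs of analytic results}\label{sec:details}

\subsection{Continuation of the zeta function}
We build $Z$ from the double zeta function of Barnes,
\[
\mathcal B(s;\alpha,\beta)=\sum_{m\ge1,\,n\ge0}(m\alpha+n\beta)^{-s}.
\]

\begin{proof}[Proof of Proposition \ref{prop:zeta}(a)]
Euler--Maclaurin summation in $n$ gives
\begin{equation}\label{eq:barnes}
\mathcal B(s;\alpha,\beta)=\frac{\alpha^{1-s}\zeta(s-1)}{(s-1)\beta}+\frac{\zeta(s)}{2\alpha^s}
+\frac{s(s+1)\beta^2}2\sum_{m\ge1}\int_0^\infty\frac{\{u\}-\{u\}^2}{(m\alpha+u\beta)^{s+2}}\,du.
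\end{equation}
The right side is holomorphic in all three variables for $\sigma>0$ and $|\arg\alpha|,|\arg\beta|<\pi/4$, except for simple poles at $s=2$ and $s=1$. The residues there are $1/(\alpha\beta)$ and $\frac12(\alpha^{-1}-\beta^{-1})$.

Subdividing a cone $\fc$ changes the sum of $\mathcal B(s;\alpha,\beta)$ over a Farey partition by
\[
\mathcal D_\fc(s)=\mathcal B(s;\alpha,\alpha+\beta-\delta_\fc)+\mathcal B(s;\alpha+\beta-\delta_\fc,\beta)-\mathcal B(s;\alpha,\beta).
\]
This expression vanishes if $\delta_\fc$ is replaced by $0$. Differentiating \eqref{eq:barnes} in $\alpha$ and $\beta$, we see that for real $\alpha,\beta,\alpha+\beta-\delta_\fc\ge c$, and for $s$ in a fixed strip and away from $1$ and $2$,
\begin{equation}\label{eq:D}
\mathcal D_\fc(s)\ll|\delta_\fc|\,|\alpha+\beta|^C(1+|t|)^3.
\end{equation}
For any Farey partition $\PP$ and $\sigma>2$, refining indefinitely gives
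\begin{equation}\label{eq:Z-series}
Z(s)=\sum_{\fc\in\PP}\Big(\mathcal B(s;\alpha,\beta)+\sum_{\fc'\subseteq\fc}\mathcal D_{\fc'}(s)\Big),
\end{equation}
where $\fc'$ runs over $\fc$ and all cones obtained from it by subdivision. By Lemma~\ref{lem:flat} and \eqref{eq:D}, the series multiplied by $(s-1)(s-2)$ converges locally uniformly in $\sigma>0$, with the required growth. The residue at $s=1$ vanishes by \eqref{eq:telescope}, and the residue at $s=2$ is $2a$ by Lemma~\ref{lem:flat}.
\end{proof}

\subsection{Nonvanishing at the zeros}

\begin{proof}[Proof of Proposition \ref{prop:zeta}(b)]
For fixed $s=\rho$, the bound \eqref{eq:D} remains valid on the complex neighborhoods of Lemma~\ref{lem:flat}. Thus \eqref{eq:Z-series} converges uniformly there, and $Z_X(\rho)$ is real-analytic.

We now pinch a curve, allowing constants to depend only on $\rho$. Let $v=(1,0)$ and $w=(0,1)$, and take $\ell(v)=\alpha\to0$ and $\tau=0$. By \eqref{eq:FN}, the lengths $\beta_j=\ell(w\pm jv)$, $j\ge0$, satisfy
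\begin{equation}\label{eq:pinch}
\beta_0\to\infty,\qquad0\le\beta_{j+1}-\beta_j\le\alpha,\qquad\beta_j=\beta_0+j\alpha+O(1).
\end{equation}
Apply \eqref{eq:Z-series} to the partition whose edges are $\pm v$ and $w+jv$ for $|j|\le J$, and let $J\to\infty$. For the two cones adjacent to $\pm v$, the inner sums are tails of a convergent series, so they tend to $0$.

Consider one of the other cones $(u,u')$, whose edges have lengths $\beta_j$ and $\beta_{j+1}$. Since $\ell(u-u')=\alpha$ is small, \eqref{eq:defect} applies. Thus the defect is at most $1$, and $u+u'$ is longer than $u$ and $u'$. The triangle inequality now gives $\ell(2u+u')\ge2\ell(u+u')-\ell(u')\ge\ell(u')$, and similarly $\ell(u+2u')\geq\ell(u)$. Hence \eqref{eq:defect} applies to both halves. By induction it applies to every subcone, and $\ell(mu+nu')\ge(m+n)(\beta_j-1)+1$ for coprime $m,n\ge0$. By \eqref{eq:small-defect} and \eqref{eq:D}, the inner sum for $(u,u')$ is $O(e^{-\beta_j})$. These errors total $O(1/\alpha)$.

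Since $\zeta(\rho)=0$, the function $\mathcal B(\rho;\cdot,\cdot)$ is symmetric. Using \eqref{eq:barnes} for the two end cones, we get
\[
\frac{Z(\rho)}2=\lim_{J\to\infty}\Big(\sum_{0\le j<J}\mathcal B(\rho;\beta_j,\beta_{j+1})+\frac{\zeta(\rho-1)\beta_J^{1-\rho}}{(\rho-1)\alpha}\Big)+O\Big(\frac1\alpha\Big).
\]
Homogeneity, the identity $\mathcal B(s;1,1)=\zeta(s-1)$, and Taylor's theorem give
\begin{align*}
\mathcal B(\rho;\beta_j,\beta_{j+1})&=\zeta(\rho-1)\beta_j^{-\rho}+O\big(\alpha\beta_j^{-1-\Real\rho}\big),\\
\frac{\beta_j^{1-\rho}-\beta_{j+1}^{1-\rho}}{(\rho-1)\alpha}&=\frac{\beta_{j+1}-\beta_j}\alpha\,\beta_j^{-\rho}+O\big(\alpha\beta_j^{-1-\Real\rho}\big).
\end{align*}
By \eqref{eq:pinch}, the error terms sum to $O(1)$, and the nonnegative numbers $1-(\beta_{j+1}-\beta_j)/\alpha$ sum to $O(1/\alpha)$. Telescoping, we conclude that
\[
\frac{\alpha Z(\rho)}2=\frac{\zeta(\rho-1)}{\rho-1}\,\beta_0^{1-\rho}+O(1).
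\]
The right side is unbounded as $\alpha\to0$, because $\Real\rho<1$ and $\zeta(\rho-1)\ne0$.
\end{proof}

\subsection{Recurrence}
We use Tur\'an's lemma in the form given by Nazarov~\cite{Nazarov}. If $p(y)=\sum_{j=1}^nc_je^{i\gamma_jy}$ with real $\gamma_j$, and $J'\subseteq J$ are intervals, then
\begin{equation}\label{eq:turan}
\sup_J|p|\le(C|J|/|J'|)^{n}\sup_{J'}|p|,
\end{equation}
where $C$ is absolute.

\begin{proof}[Proof of Lemma \ref{lem:recur}]
The hypothesis and \eqref{eq:laplace} give $F(\frac12+x+it)\ll x^{-1}(\log\frac1x)^\kappa$ as $x\to0^+$, so the poles are simple. Choose an admissible $V'\in[V+3,V+4]$, and write $P^*=P_{V'}$. This is a trigonometric polynomial with $n\ll V\log V$ frequencies, of which $O(\log V)$ lie in any unit interval. By \eqref{eq:P-trivial} on $[-1,1]$ and \eqref{eq:turan},
\begin{equation}\label{eq:crude}
P^*(y)\ll V^C(C+C|y|)^n.
\end{equation}

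Let $\eta=c_1/(2\log V)$. Fix a smooth function supported in $[-1,1]$, of integral $1$, whose Fourier transform is $O(\exp(-|y|^{1/2}))$, and rescale it to $[-\eta,\eta]$, preserving the integral. For an interval $I\subseteq[-V-\eta,V+\eta]$, let $k_I$ be the function whose Fourier transform is the convolution of this bump with $\mathbf 1_I$. Then
\[
k_I(y)\ll\min(V,|y|^{-1})\exp(-|\eta y|^{1/2}).
\]
The transform of $f-\mathbf 1_{y>0}P^*$, in the sense of \eqref{eq:laplace}, is $F$ minus its polar parts up to height $V'$. By Cauchy's formula, this function and its derivative are $O(V^C)$ near the segment $\sigma=\frac12$, $|t|\le V+1$. Fourier inversion and one integration by parts give
\[
(f-\mathbf 1_{y>0}P^*)*k_I(y)\ll V^C/y\qquad(y\ge1).
\]
Put $Y=\exp(V\log^3V)$. For $y\ge Y^{1/3}$, \eqref{eq:crude} shows that $(\mathbf 1_{y<0}P^*)*k_I(y)\ll1$. Therefore
\begin{equation}\label{eq:far}
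P^**k_I(y)=f*k_I(y)+O(1)\ll V^\kappa\log^2V\qquad(Y^{1/3}\le y\le Y).
\end{equation}

If $I=[-V-\eta,V+\eta]$, then $P^**k_I=P_V$ because $V$ is admissible. If $|I|\le1$, then $P^**k_I$ has $O(\log V)$ frequencies, so \eqref{eq:turan} and \eqref{eq:far} bound it by $V^C$ on all of $[-Y,Y]$. Adding $O(V)$ such pieces, we obtain $|P_V|\le V^{C_2}$ on $[-Y,Y]$ for some constant $C_2$.

Give the space of trigonometric polynomials with the frequencies of $P_V$ the supremum norm on $[-Y/2,Y/2]$. Evaluation at each multiple of $Y^{1/2}$ in $[0,Y/4]$ is a functional of norm at most $1$. The unit ball of the dual space is covered by $\exp(O(V\log^2V))$ sets of diameter $V^{-C_2}$. Hence two of these functionals, at $u_1<u_2$ say, differ by at most $V^{-C_2}$. For $|y|\le V$, apply their difference to the polynomial $u\mapsto P_V(y+u-u_1)$, which has norm at most $V^{C_2}$. We find that
\[
|P_V(y)-P_V(y+u_2-u_1)|\le1.
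\]
Since $Y^{1/3}\le y+u_2-u_1\le Y$, the bound \eqref{eq:P-bound} follows from \eqref{eq:far}.
\end{proof}

\section{Conclusions and conjectures}

The upper bounds of Theorem~\ref{thm:order} use only the condition \eqref{eq:dioph}. On the modular torus, each $\theta_\fc$ is a ratio of logarithms of quadratic units. The theory of linear forms in logarithms gives an exponent of $q$ that grows with $|\fc|$, which is too weak. The lower bounds use only the nonvanishing of $Z_X$ at the zeros. The following would therefore extend Theorem~\ref{thm:order} to the Markoff numbers.

\begin{conj}
The modular torus is Diophantine, and its function $Z_X$ vanishes at no nontrivial zero of $\zeta(s)$.
\end{conj}

Two questions remain even for typical surfaces. The first concerns the gap between parts (a) and (b) of Theorem~\ref{thm:order}, and the second the sign of the large values in Theorem~\ref{thm:omega}.

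\begin{quest}
Does the Riemann hypothesis imply that $E_X(L)\ll L^{1/2+\eps}$ for almost every $X$?
\end{quest}

\begin{quest}
Is $E_X(L)=\Omega_\pm(L^{1/2}(\log\log L)^\kappa)$ for every $\kappa<\frac14$?
\end{quest}

\end{document}
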